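# Optimal classical simulation of the quantum singular value transformation by block Kaczmarz steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum singular value transformation (QSVT) applies a bounded polynomial of degree $d$ to a matrix $A$ held in a sampling data structure, at a cost of about $d\|A\|_F$. The size of its advantage over classical algorithms using the same data structure has been an open problem. The best classical simulation known to us takes $\tilde O(d^{11}\|A\|_F^4/\varepsilon^2)$ operations, while the known lower bounds are quadratic in $\|A\|_F$. We show that the advantage is quartic. Our algorithm runs Chebyshev recurrences in which every matrix-vector product is an averaged block Kaczmarz step with an extrapolated stepsize. It takes $\tilde O(d^4\|A\|_F^4/\varepsilon^2)$ operations, and we prove that this is optimal in the three parameters jointly, up to logarithmic factors. We also prove that the exponent four cannot be lowered for the two tasks that the quantum algorithm performs: drawing one sample from the output vector, and estimating one of its entries to constant accuracy.

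## 1. Introduction

Let $A\in\mathbb R^{n\times n}$ be symmetric with $\|A\|\le 1\le\|A\|_F$, let $b$ be a unit vector, and let $p$ be a real polynomial of degree at most $d$ with $|p|\le1$ on $[-1,1]$. For $\varepsilon\in(0,1)$ we consider the problem

$$\text{find } y \quad\text{such that}\quad \|y-p(A)b\|\le\varepsilon. \tag{1.1}$$

Regression, low-rank projection and Hamiltonian simulation all reduce to (1.1) [2, 6, 9]. The cost should not depend on $n$, so the input is given by *sampling and query access* [18]. One oracle call does one of the following:

- returns an entry of $A$ or $b$, the norm of a row $a_i$, or $\|A\|_F$;
- draws a row index $i$ with probability $\|a_i\|^2/\|A\|_F^2$;
- draws a coordinate of $b$, or of a given row, with probability proportional to its square.

These oracles can be set up in time linear in the size of the input. The output is a short description of $y$, from which one can compute entries and draw an index $i$ with probability $y_i^2/\|y\|^2$. We count oracle calls, random draws and real arithmetic operations at unit cost.

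The singular value transformation of a rectangular matrix $M$ by an even or odd polynomial is the case $A=\begin{pmatrix}0&M\\M^T&0\end{pmatrix}$. There the oracles are built for both $M$ and $M^T$.

### 1.1. Quantum and quantum-inspired methods

Suppose that the oracles can be called coherently and that $\|A\|\le1/2$. Then QSVT estimates $|(p(A)b)_i|$ within $\varepsilon$ using $\tilde O(d\|A\|_F/\varepsilon)$ calls. If $\|p(A)b\|=\Omega(1)$, it samples from $p(A)b$ using $\tilde O(d\|A\|_F)$ calls [9].

Tang [18] discovered that classical algorithms in this model can also avoid any polynomial dependence on $n$. Chia et al. [6] solved (1.1) in $\tilde O(d^{22}\|A\|_F^6/\varepsilon^6)$ operations. Bakshi and Tang [2] combined sketching with the Clenshaw recurrence and obtained

$$\tilde O\big(d^{11}\|A\|_F^4/\varepsilon^2\big). \tag{1.2}$$

In applications $d$ is a condition number or an evolution time, so its exponent matters. *As far as we know, (1.2) has not been improved, and the correct power of $d$ has been unknown.*

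### 1.2. Extrapolated block steps

Necoara [14] studied a Kaczmarz method that averages the projections onto a random block $J$ of $\tau$ rows and then extrapolates. For a residual $r$, its correction is

$$\frac{\alpha}{\tau}\sum_{i\in J}\frac{r_i}{\|a_i\|^2}\,a_i. \tag{1.3}$$

We use two observations from [14]. Averaging allows a stepsize $\alpha$ far above $2$. Moreover, the expected iterates obey a deterministic polynomial recurrence, which can be chosen to be of Chebyshev type.

For linear systems, stochastic gradient and Kaczmarz iterations with sampled inner products were brought to the present model in [8, 16]. Those iterations are contractive, so old errors decay. *A general polynomial provides no contraction, and the errors of all $d$ steps must be controlled together.*

### 1.3. Lower bounds

Mande and Shao [12] proved lower bounds quadratic in $\|A\|_F$ by communication complexity. The Forrelation problem [1, 4, 17] also gives an essentially quadratic bound, because its matrices have $\|A\|_F^2$ of the order of their dimension. The exponential separations in [10, 13] concern sparse matrices of large Frobenius norm. Bounds close to the square of the stable rank are known for related problems, but for nonadaptive testers and linear sketches [3, 11]. *We know of no result showing that the advantage of QSVT exceeds a quadratic one as a function of $\|A\|_F$.*

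### 1.4. Outline

Section 2 lists the results. Section 3 describes how vectors are stored and analyzes one block step. Section 4 contains the algorithms and Section 5 the lower bounds. The facts about Chebyshev polynomials are collected in the Appendix.

### 1.5. Notation

We write $\|\cdot\|$ for the Euclidean and spectral norms, and

$$F=\|A\|_F^2,\qquad K=d^2F.$$

The notation $\tilde O$ hides polylogarithmic factors in $d$, $F$ and $1/\varepsilon$. The Chebyshev polynomials of the first and second kind are $T_j$ and $U_j$, with $U_{-1}=0$. A polynomial is *bounded* if its modulus is at most $1$ on $[-1,1]$. Its coefficients $c_j$ are those of the expansion $c_0/2+\sum_{j\ge1}c_jT_j$. Finally, $\Lambda_D=2+2\log(D+1)$.

## 2. Contributions

### 2.1. General framework

Each iterate is stored as a combination of $b$ and rows of $A$. We track its Euclidean norm and also the sum of the norms of its terms, which we call its *mass*. The norm determines the block size $\tau$. The mass determines how many terms $m$ must be sampled to estimate one entry. A block step costs $O(\tau m)$ and is exactly unbiased, so errors from different steps are orthogonal.

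### 2.2. Algorithms

We use two recurrences.

1. Away from the eigenvalues $\pm1$, errors are not amplified, but mass accumulates. There we take $\tau\approx dF/\varepsilon^2$ and $m\approx d^2F$.
2. Near $\pm1$, errors are amplified by a factor $d$, but the mass can be reset at every step. There we take $\tau\approx d^3F/\varepsilon^2$ and $m\approx F$.

In both cases $d\tau m\approx K^2/\varepsilon^2$. We split $p$ into two parts, one for each recurrence.

### 2.3. Complexity bounds

| Task | Classical upper bound (Theorem 4.3) | Classical lower bound | Quantum cost [9] |
|---|---|---|---|
| Entries of a solution of (1.1) | $\tilde O(K^2/\varepsilon^2)$ | $\Omega(K^2/\varepsilon^2)$, Theorem 5.2(i) | |
| One sample, constant error | $\tilde O(K^2)$ | $\Omega(K^2/\log K)$, Theorem 5.2(ii) | $\tilde O(K^{1/2})$ |
| One entry, constant error | $\tilde O(K^2)$ | $\Omega(K^{2-2\eta})$, Theorem 5.4 | $\tilde O(K^{1/2})$ |

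*Table 1. Here $K^{1/2}=d\|A\|_F$. The second row assumes $\|p(A)b\|=\Omega(1)$. In the third row $\eta\in(0,1)$ is arbitrary, and the error is a constant depending on $\eta$. The quantum costs assume $\|A\|\le1/2$, which holds for all our hard instances.*

The lower bounds hold for adaptive randomized algorithms. They are worst-case bounds over $A$, $b$ and $p$ in the oracle model above. They do not apply to algorithms that inspect the whole input during preprocessing for other purposes.

## 3. Preliminaries

### 3.1. Lists

A *list* is a vector together with a representation

$$x=\beta b+\sum_{l=1}^s\gamma_la_{i_l}.$$

Its *length* is $s$, and its *mass* is $\mu(x)=\sum_l|\gamma_l|\,\|a_{i_l}\|$. An entry of $x$ can be computed in $O(s+1)$ operations.

A list can be shortened by Maurey's sampling argument [15]. Draw $m$ terms independently, choosing term $l$ with probability $|\gamma_l|\|a_{i_l}\|/\mu(x)$, and set

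$$\operatorname{Thin}_m(x)=\beta b+\frac{\mu(x)}m\sum_{l\text{ drawn}}\operatorname{sign}(\gamma_l)\frac{a_{i_l}}{\|a_{i_l}\|}.$$

If $\mu(x)=0$, return $\beta b$. The new list has mass $\mu(x)$. Its $m$ terms are independent and have norm $\mu(x)/m$, so

$$\mathbf E\operatorname{Thin}_m(x)=x,\qquad \mathbf E\|\operatorname{Thin}_m(x)-x\|^2\le\mu(x)^2/m. \tag{3.1}$$

After an alias table is built in $O(s)$ operations, each draw costs $O(1)$. For a random list we define

$$\nu(x)=\mathbf E\big[\|x\|^2+\mu(x)^2/m\big].$$

One can sample from a list by rejection, as in [18]. Let $w^l$ be its nonzero terms, including $\beta b$, and let $\bar\mu=\sum_l\|w^l\|=|\beta|+\mu(x)$. Choose $l$ with probability $\|w^l\|/\bar\mu$ and draw a coordinate of $w^l$. This proposes $i$ with probability

$$\omega_i=\frac1{\bar\mu}\sum_l\frac{(w^l_i)^2}{\|w^l\|}.$$

By the Cauchy–Schwarz inequality, $x_i^2\le\bar\mu^2\omega_i$. Accepting with probability $x_i^2/(\bar\mu^2\omega_i)$ gives an exact sample from $x$, at expected cost

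$$O\big((s+1)\bar\mu^2/\|x\|^2\big). \tag{3.2}$$

### 3.2. Basic block step

Given a list $x$, draw $i_1,\dots,i_\tau$ with probabilities $\|a_i\|^2/F$, and draw $\tau$ copies $\hat x^1,\dots,\hat x^\tau$ of $\operatorname{Thin}_m(x)$, all independently. Define

$$\operatorname{RBK}(x)=\frac F\tau\sum_{t=1}^\tau\frac{\hat x^t_{i_t}}{\|a_{i_t}\|^2}\,a_{i_t}.$$

This is (1.3) with the extrapolated stepsize $\alpha=F$ and estimated residuals. Only one entry of each copy is needed. The cost is therefore $O(\tau m)$ plus the length of $x$, and the output is a list of length $\tau$.

**Lemma 3.1.** *Let $x$ be a random list and let $g=\operatorname{RBK}(x)$ be computed with fresh randomness. Then*

$$\mathbf E[g\mid x]=Ax,\qquad \mathbf E\|g-Ax\|^2\le F\nu(x)/\tau,\qquad \mathbf E\,\mu(g)^2\le F\nu(x).$$

*Proof.* Condition on $x$. Then $g$ is the average of $\tau$ independent copies of $X=F\hat x_ia_i/\|a_i\|^2$. Since $A$ is symmetric, $\mathbf EX=\sum_ix_ia_i=Ax$. By (3.1),

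$$\mathbf E\|X\|^2=F\sum_{i:\,a_i\ne0}\mathbf E\hat x_i^2\le F\big(\|x\|^2+\mu(x)^2/m\big).$$

This proves the first two claims. The mass of $g$ is the average of the norms of the copies, so Jensen's inequality gives the third. ∎

### 3.3. Preliminary probability results

Section 5 uses the following known bounds.

**(P1)** [20] An $h\times h$ matrix of independent standard Gaussians has norm at most $2\sqrt h+\lambda$ with probability at least $1-e^{-\lambda^2/2}$.

**(P2)** [20] There is an absolute constant $C_0\ge2$ with the following property. If $N\ge n$, an $n\times N$ matrix of independent uniform entries $\pm N^{-1/2}$ has norm at most $C_0$ with probability $1-o(1)$ as $n\to\infty$.

**(P3)** [19] Let $Y_k$ be a martingale of $n\times n$ matrices with $Y_0=0$ and increments $\|X_k\|\le\delta$. Suppose that $\sum_k\mathbf E_{k-1}X_kX_k^T$ and $\sum_k\mathbf E_{k-1}X_k^TX_k$ have norm at most $\delta^2$ almost surely. Then

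$$\mathbf P\big(\sup_k\|Y_k\|\ge\lambda\delta\big)\le2n\exp\big(-\lambda^2/(2+2\lambda/3)\big).$$

## 4. Block Kaczmarz algorithms for matrix polynomials

### 4.1. Block Kaczmarz algorithm with Chebyshev recurrence

Let $f$ be a bounded polynomial of degree at most $D$, where $D\ge1$, with coefficients $c_j$. As in [2], we evaluate it by the Clenshaw recurrence [7]. We do not first replace $A$ by a fixed sketch. Instead, each product uses a new block of rows.

**Algorithm 4.1** (input: a list $z$).

1. Set $u_{D+1}=0$ and $u_D=c_Dz$.
2. For $k=D-1,\dots,0$, compute $g_k=\operatorname{RBK}(u_{k+1})$ and set $u_k=2g_k-u_{k+2}+c_kz$.
3. Return $y=(u_0-u_2)/2$.

Each $u_k$, and also $y$, is stored as a linear combination of the lists $z,g_{D-1},\dots,g_0$, with one scalar coefficient for each list. The next theorem does not need the assumption $F\ge1$.

**Theorem 4.1.** *Let $\Gamma\ge\min\{D+1,(1-\|A\|^2)^{-1/2}\}$, $\tau\ge16D\Gamma^2F$ and $m\ge32D^2F$. Then $\mathbf E[y\mid z]=f(A)z$ and*

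$$\mathbf E\|y-f(A)z\|^2\le16D\Lambda_D^2\Gamma^2F\,\nu(z)/\tau.$$

*Moreover, $y=f(0)z+y'$, where $y'$ has no $b$ term, has length at most $D\tau$, and satisfies*

$$\mathbf E\,\mu(y')^2\le16D^2\Lambda_D^2\Gamma^2F\,\nu(z).$$

*If $z$ has length $s$, the cost is $O(D(\tau m+D\tau+s))$.*

*Proof.* Put $R=\max_k\nu(u_k)$, which is finite whenever $\nu(z)$ is. Let $\xi_k=2(g_k-Au_{k+1})$. By Lemma 3.1, the $\xi_k$ are martingale differences in the order of computation, and $\mathbf E\|\xi_k\|^2\le4FR/\tau$.

Let $q_k=\sum_{j=k}^Dc_jU_{j-k}$. We solve the recurrence twice, first with the $\xi_j$ as inputs and then with the $g_j$ as inputs:

$$u_k=q_k(A)z+\sum_{j=k}^{D-1}U_{j-k}(A)\xi_j=q_k(0)z+2\sum_{j=k}^{D-1}U_{j-k}(0)g_j. \tag{4.1}$$

The second expression is the stored list. By (A.1) and Lemma A.1,

$$\|q_k(A)\|\le\Lambda_D\Gamma,\quad \|U_{j-k}(A)\|\le\Gamma,\quad |q_k(0)|\le\Lambda_D,\quad |U_{j-k}(0)|\le1.$$

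Orthogonality of martingale differences in the first expression gives

$$\mathbf E\|u_k\|^2\le\Lambda_D^2\Gamma^2\,\mathbf E\|z\|^2+4D\Gamma^2FR/\tau.$$

The second expression gives $\mu(u_k)\le\Lambda_D\mu(z)+2\sum_j\mu(g_j)$. Hence, by Lemma 3.1,

$$\mathbf E\,\mu(u_k)^2\le2\Lambda_D^2\,\mathbf E\,\mu(z)^2+8D^2FR.$$

With our choices of $\tau$ and $m$, these two bounds imply $R\le2\Lambda_D^2\Gamma^2\nu(z)+R/2$. Thus $R\le4\Lambda_D^2\Gamma^2\nu(z)$.

Since $U_j-U_{j-2}=2T_j$ for $j\ge1$, equation (4.1) yields

$$y=f(A)z+\tfrac12\xi_0+\sum_{j=1}^{D-1}T_j(A)\xi_j=f(0)z+g_0+2\sum_{j=1}^{D-1}T_j(0)g_j.$$

As $\|T_j(A)\|\le1$, the mean square error is at most $4DFR/\tau$. Also $\mathbf E\,\mu(y')^2\le4D^2FR$. Finally, each of the $D$ block steps acts on a list of length at most $s+D\tau$. ∎

For $\|A\|\le1/2$ we may take $\Gamma=2$ and $z=b$, and Theorem 4.1 already solves (1.1) in $\tilde O(K^2/\varepsilon^2)$ operations. For $\|A\|=1$ it loses a factor $d^2$. The next subsection recovers this factor.

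### 4.2. Block Kaczmarz algorithm with damped recurrence

The mass in Algorithm 4.1 grows because the term $-u_{k+2}$ carries old rows forward. By Theorem 4.1, a polynomial that vanishes at zero returns only new rows. We therefore insert a polynomial that vanishes at zero and is close to $1$ for $1/2\le|x|\le1$:

$$\phi(x)=1-(1-x^2)^L.$$

Let $c_j$ now be the coefficients of $p$, and define

$$p_\phi=\frac{c_0}2+\sum_{j=1}^dc_j\phi^jT_j.$$

This polynomial is bounded, by Lemma A.1(ii).

The polynomials $f_1=x\phi$ and $f_2=\phi^2$ are bounded, vanish at zero, and have degree at most $\ell=4L$. Let $\mathcal F_1$ and $\mathcal F_2$ denote Algorithm 4.1 for these polynomials, and put

$$G=16\ell^2(\ell+1)^2\Lambda_\ell^2F.$$

Suppose $\tau,m\ge G$. By Theorem 4.1 with $\Gamma=\ell+1$, the list $\mathcal F_i(z)$ has conditional mean $f_i(A)z$ and length at most $\ell\tau$, and

$$\mathbf E\|\mathcal F_i(z)-f_i(A)z\|^2\le G\nu(z)/\tau,\qquad \mathbf E\,\mu(\mathcal F_i(z))^2\le G\nu(z). \tag{4.2}$$

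**Algorithm 4.2.**

1. Set $u_{d+1}=0$ and $u_d=c_db$.
2. For $k=d-1,\dots,1$, set $u_k=2\mathcal F_1(u_{k+1})-\mathcal F_2(u_{k+2})+c_kb$.
3. Return $y=\mathcal F_1(u_1)-\mathcal F_2(u_2)+c_0b/2$.

**Theorem 4.2.** *If $\tau\ge36d^3G$ and $m\ge36G$, then Algorithm 4.2 costs $O(d\ell\tau m)$ and*

$$\mathbf E\|y-p_\phi(A)b\|^2\le72d^3\Lambda_d^2G/\tau,\qquad \mathbf E\,\mu(y)^2\le32d^2\Lambda_d^2G.$$

*Proof.* Put $R=\max_k\nu(u_k)$. For $1\le k<d$, let $\zeta_k$ be $u_k$ minus its conditional mean given the earlier steps. Define $\zeta_0$ in the same way from $y$, and set $\zeta_d=0$. By (4.2) and the triangle inequality in $L^2$,

$$\mathbf E\|\zeta_k\|^2\le9GR/\tau,\qquad \mathbf E\,\mu(u_k)^2\le9GR,\qquad \mathbf E\,\mu(y)^2\le4GR.$$

The polynomials $V_j=\phi^jU_j$, with $V_{-1}=0$, satisfy $V_j=2f_1V_{j-1}-f_2V_{j-2}$ for $j\ge1$. Therefore

$$u_k=\sum_{j=k}^dV_{j-k}(A)(c_jb+\zeta_j).$$

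Apply Lemma A.1(i) at each eigenvalue $x$ of $A$, with $\rho=\phi(x)$. It shows that the deterministic part of $u_k$ has norm at most $(d+1)\Lambda_d$. Also $\|V_{j-k}(A)\|\le d$, because $k\ge1$. It follows that

$$R\le(d+1)^2\Lambda_d^2+9d^3GR/\tau+9GR/m\le(d+1)^2\Lambda_d^2+R/2.$$

Thus $R\le8d^2\Lambda_d^2$, which gives the bound on the mass.

Next, $f_1V_{j-1}-f_2V_{j-2}=\phi^j(xU_{j-1}-U_{j-2})=\phi^jT_j$ for $j\ge1$. Hence

$$y=p_\phi(A)b+\sum_{j=0}^{d-1}(\phi^jT_j)(A)\,\zeta_j,$$

and the mean square error is at most $9dGR/\tau$.

There are $2d$ calls of Algorithm 4.1, each on a list of length at most $2\ell\tau$. Since $m\ge\ell$, each call costs $O(\ell\tau m)$. ∎

### 4.3. Combining the two recurrences

The remainder $p-p_\phi$ is negligible near $\pm1$. This lets us rewrite it as a polynomial in $A/2$, to which Theorem 4.1 applies with $\Gamma=2$. The change of variable is similar to the uniform amplification of [9].

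**Theorem 4.3.** *In $\tilde O(K^2/\varepsilon^2)$ operations one can compute a list $y$ such that, with probability at least $0.9$:*

1. *$\|y-p(A)b\|\le\varepsilon$;*
2. *any entry of $y$ can be computed in $\tilde O(K/\varepsilon^2)$ operations;*
3. *a sample from $y$ can be drawn in $\tilde O(K^2/(\varepsilon^2\|y\|^2))$ expected operations.*

*Proof.* Choose $L=O(\log(2d/\varepsilon))$ so that $2d^2(3/4)^L\le\varepsilon/100$. The polynomial $r=p-p_\phi$ has degree at most $D_1=d(2L+1)$, and $|r|\le2$ on $[-1,1]$. By Markov's polynomial inequality, $|r'|\le2D_1^2$ there. Since $|c_j|\le2$ and $1-\phi^j\le j(1-\phi)$,

$$|r(x)|\le2d^2(3/4)^L\le\varepsilon/100\qquad\text{for }1/2\le|x|\le1. \tag{4.3}$$

Let $\psi$ be the polynomial of Lemma A.2 with $\delta=\varepsilon/(100D_1^2)$. Then $f=\frac12r\circ\psi$ is bounded and has degree at most $D=\tilde O(d)$. We claim that

$$|2f(x/2)-r(x)|\le\varepsilon/25\qquad\text{for }|x|\le1. \tag{4.4}$$

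If $|x|\le1/2$, then $|\psi(x/2)-x|\le\delta$, so the error is at most $2D_1^2\delta=\varepsilon/50$. If $|x|\ge1/2$, then $1/2-\delta\le|\psi(x/2)|\le1$. By (4.3), the error is then at most $2D_1^2\delta+2\varepsilon/100$. This proves (4.4). The coefficients of $f$ can be computed by polynomial arithmetic in $\tilde O(d^3)$ operations.

Run Algorithm 4.2 with $m=\lceil36G\rceil=\tilde O(F)$ and $\tau=\tilde O(d^3F/\varepsilon^2)$. Its output $y_1$ satisfies

$$\mathbf E\|y_1-p_\phi(A)b\|^2\le\varepsilon^2/400.$$

Run Algorithm 4.1 for the polynomial $f$, the matrix $A/2$ and the list $b$, with $m=\tilde O(d^2F)$ and $\tau=\tilde O(dF/\varepsilon^2)$. Its output $y_2$ satisfies

$$\mathbf E\|2y_2-2f(A/2)b\|^2\le\varepsilon^2/400.$$

Both runs cost $\tilde O(d^4F^2/\varepsilon^2)$. The two theorems also give an explicit bound $\mathbf E\,\mu(y_1+2y_2)^2\le M$ with $M=\tilde O(K)$.

Let $y=\operatorname{Thin}_s(y_1+2y_2)$ with $s=\lceil400M/\varepsilon^2\rceil$. By (3.1) and (4.4),

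$$\big(\mathbf E\|y-p(A)b\|^2\big)^{1/2}\le\varepsilon/25+3\varepsilon/20<\varepsilon/5.$$

So, with probability at least $1-1/25-1/20>0.9$, the error is at most $\varepsilon$ and $\mu(y)^2\le20M$. The coefficient of $b$ in $y$ is $c_0/2+2f(0)$, which has modulus at most $3$. The last two claims follow from Section 3.1 and (3.2). ∎

The standard polynomial approximations of [9] give the usual applications. If the nonzero singular values of $A$ are at least $\sigma$, we obtain $A^\dagger b$ within $\varepsilon/\sigma$ in $\tilde O(\|A\|_F^4/(\sigma^4\varepsilon^2))$ operations. For $t\ge1$, we obtain the real and imaginary parts of $e^{\mathrm itA}b$ within $\varepsilon$ in $\tilde O(t^4\|A\|_F^4/\varepsilon^2)$ operations. The bound (1.2) gives eleventh powers of $1/\sigma$ and $t$.

## 5. Lower bounds for classical algorithms

In this section $F\ge2$ is a prescribed upper bound on $\|A\|_F^2$, and $K=d^2F$. An *admissible instance* has $\|A\|\le1/2$ and $1\le\|A\|_F^2\le F$, with $p$ bounded, even or odd, and of degree at most $d$.

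We first embed a product of matrices in such an instance. Put $C=2C_0$, with $C_0$ from (P2).

**Lemma 5.1.** *Let $d\ge r$ and $0<\theta\le1/2$. Let $S_1,\dots,S_r$ be matrices of compatible sizes with $\|S_j\|\le C_0$ and $\sum_j\|S_j\|_F^2\le K/r^2$, and let $b$ be a unit vector. There is an admissible instance, with $b$ padded by zeros, such that $\|p(A)b\|\le\theta^r$ and one block of $p(A)b$ equals*

$$(\theta/C)^r(S_r\cdots S_1b+e),\qquad\text{where}\quad \|e\|\le r\theta^2C^r\|S_1b\|.$$

*The polynomial depends only on $d$ and $r$. Each entry of $A$ is a constant or a fixed multiple of one entry of some $S_j$.*

*Proof.* Let $B$ be the symmetric block tridiagonal matrix with blocks indexed by $0,\dots,r$, zero diagonal blocks, and $(j,j-1)$ block $S_j/C$. Then $\|B\|\le1$. Place $b$ in block $0$. Block $r$ of $B^rb$ is then $C^{-r}S_r\cdots S_1b$.

Let $k$ be the largest odd integer not exceeding $d/r$, so that $k\ge d/(3r)$. Set

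$$A=(\theta B/k)\oplus\tfrac12I_4,\qquad p(x)=\sin^r(k\arcsin x)=(\pm T_k(x))^r.$$

Then $1\le\|A\|_F^2\le1+9F/32\le F$, so the instance is admissible.

For $|s|\le1/2$, the number $\sin(k\arcsin(s/k))$ has modulus at most $|s|$ and differs from $s$ by at most $|s|^3$. Thus $|p(s/k)|\le|s|^r$ and $|p(s/k)-s^r|\le r|s|^{r+2}$. By the spectral theorem, $\|p(A)b\|\le\theta^r$ and

$$\|p(A)b-\theta^rB^rb\|\le r\theta^{r+2}\|Bb\|\le r\theta^{r+2}\|S_1b\|.\qquad ∎$$

We call block $r$ the *output block*. In all instances below, the moduli of the entries of $A$ are given to the algorithm. Norm queries and samples can then be simulated for free, and only entry queries matter.

Our random instances are admissible with probability $1-o(1)$. On the remaining inputs, we stop the algorithm when its budget of calls is spent.

### 5.1. Case 1: entries and samples of the output vector

Say that an algorithm *solves (1.1) with $Q$ calls* if the following holds. The input and the random seed determine a vector $y$ that satisfies (1.1) with probability at least $0.9$. Any requested entry of $y$ is returned after at most $Q$ oracle calls, including those used to build the description of $y$. We assume nothing about the form of this description.

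**Theorem 5.2.** *There are absolute constants $c,\varepsilon_0,K_0>0$ such that the following hold for $d\ge2$ and $K\ge K_0$.*

*(i) If $\varepsilon\le\varepsilon_0$, solving (1.1) on all admissible instances requires at least $cK^2/\varepsilon^2$ calls.*

*(ii) Sampling from $p(A)b$ within total variation distance $\varepsilon_0$ requires at least $cK^2/\log K$ calls, even on admissible instances with $\|p(A)b\|\ge c$.*

Part (ii) adapts the Fourier sampling argument of Aaronson and Ambainis [1].

*Proof.* Let $n$ be the largest power of two not exceeding $K/8$, and let $N\ge n$. Let $S_1$ be an $n\times N$ matrix of independent uniform entries $\pm N^{-1/2}$. Let $S_2$ be the orthogonal Hadamard matrix of order $n$, and let $b=N^{-1/2}(1,\dots,1)^T$. We apply Lemma 5.1 with $r=2$.

Put $w=S_2S_1b$. Every entry $w_i$ is a sum of all $nN$ random signs, with coefficients $\pm1/(N\sqrt n)$. By Chebyshev's inequality and (P2), with probability $1-o(1)$ we have

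$$\|S_1\|\le C_0,\qquad \tfrac12\sqrt{n/N}\le\|w\|=\|S_1b\|\le2\sqrt{n/N}. \tag{5.1}$$

(i) Fix $\theta$ with $4\theta^2C^2\le1/200$, and take $N=\lfloor n(\theta/C)^4/(200\varepsilon)^2\rfloor$. This is at least $n$ if $\varepsilon_0$ is small. Let $\hat w$ be the output block of $y$, multiplied by $(C/\theta)^2$. When (1.1) and (5.1) hold,

$$\|\hat w-w\|\le(C/\theta)^2\varepsilon+\|e\|\le0.01\sqrt{n/N}.$$

For an independent uniform index $i$, we therefore have $|\hat w_i-w_i|\le0.1/\sqrt N$ with probability at least $0.8$.

Suppose $Q\le nN/2$. Condition on $i$, the seed and the answers to the queries. Then $\hat w_i$ is fixed, while at least $nN/2$ signs remain independent and uniform. Their contribution to $w_i$ has variance at least $1/(2N)$. By the central limit theorem, it falls in a given interval of length $0.2/\sqrt N$ with probability at most $0.2/\sqrt\pi+o(1)$. This is a contradiction. Hence $Q>nN/2=\Omega(K^2/\varepsilon^2)$.

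(ii) Take $N=n$. Put $\rho=1/(16C^4)$ and $\lambda=\rho/400$, and choose $\theta$ with $4\theta^2C^2\le\lambda$. Let $\varepsilon_0\le\lambda^2$.

Under (5.1), we have $\|e\|\le\lambda$ and $\|w+e\|\ge1/4$. Thus $\|p(A)b\|=\Omega(1)$, and an exact sample lies in the output block with probability at least $\rho$. Let $Z$ be the set of indices of that block with $|w_i|\le\lambda/\sqrt n$. The restriction of $w+e$ to $Z$ has norm at most $2\lambda$. So the algorithm returns an index in $Z$ with probability at most $64\lambda^2+\varepsilon_0+o(1)$.

Suppose $Q\le n^2/(4\log n)$. For each $i$, the contribution of the queried signs to $w_i$ is a martingale with at most $Q$ increments $\pm n^{-3/2}$. By Azuma's inequality and a union bound, all these contributions have modulus at most $n^{-1/2}$, except with probability $2/n$.

Condition on a run with this property that returns an index $i$ in the output block. The unqueried part of $\sqrt n\,w_i$ is asymptotically standard Gaussian. The Gaussian density exceeds $0.18$ on $[-5/4,5/4]$, so $i\in Z$ with conditional probability at least $\lambda/3$. Consequently,

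$$(\rho-\varepsilon_0)\lambda/3\le64\lambda^2+\varepsilon_0+o(1).$$

The left side exceeds $133\lambda^2$ and the right side is at most $65\lambda^2+o(1)$, which is a contradiction. ∎

Theorems 4.3 and 5.2(i) show that the complexity of (1.1) is $\tilde\Theta(d^4\|A\|_F^4/\varepsilon^2)$.

### 5.2. Case 2: one entry to constant accuracy

The entries $w_i$ above are tiny. To make a large entry hard to compute, we use a longer product.

Fix $\eta\in(0,1)$ and a multiple $q$ of $3$ with $q\ge12/\eta$. Let $n$ be even and put $h=\lfloor n^{1-\eta}\rfloor$. Let $b,b'$ be orthogonal vectors with entries $\pm n^{-1/2}$. Let $W_1,\dots,W_q$ be $n\times n$ matrices of independent $N(0,1/n)$ entries, and let $g\sim N(0,I_n)$ be independent of them. For $t\in[0,\pi/2]$ define

$$v_0=b\cos t+b'\sin t,\qquad z_j=W_jv_{j-1},\qquad v_j=z_j/\|z_j\|,\qquad u=v_q+g/n. \tag{5.2}$$

**Lemma 5.3.** *Suppose that an algorithm is given $u$, adaptively queries at most $h^2$ entries of $W_1,\dots,W_q$, and outputs a bit. Let $\Phi(t)$ be the probability that it outputs $1$. Then $|\Phi(\pi/2)-\Phi(0)|\le n^{-1/2+o(1)}$, uniformly over algorithms.*

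The idea is to move $v_0$ while holding the revealed entries fixed. The unrevealed entries absorb most of the motion, and what remains contracts over every three factors.

*Proof.* By fixing the seed, we may assume that the algorithm is deterministic. We count only queries to entries not yet revealed. When a row or column of some $W_j$ has received $h$ counted queries, we call it *heavy* and reveal the rest of it, one entry at a time. Other rows and columns are *light*. Each $W_j$ has at most $h$ heavy rows and $h$ heavy columns. A light row therefore has fewer than $2h$ revealed entries.

Let $\mathcal T$ be the final record of revealed positions and values. Let $M_j$ be $W_j$ with its unrevealed entries replaced by zero. Let $P_{j,a}$ be the coordinate projector onto the unrevealed positions in row $a$ of $W_j$.

*Step 1: reduction to a derivative.* Let $\varphi$ be the density of $g/n$, and let $\mathbf E_t$ denote expectation in experiment (5.2). For a nonnegative function $\Psi$ of $(u,\mathcal T,z_1,\dots,z_q)$,

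$$\mathbf E_t\Psi=\int\mathbf E_W\big[\varphi(u-v_q)\Psi\big]\,du. \tag{5.3}$$

Inside the integral, the algorithm is run with $u$ fixed. The law of $\mathcal T$ then does not depend on $t$. Given $\mathcal T$, the unrevealed entries are independent $N(0,1/n)$ variables. So, inside the integral, we may generate the $z_j$ by

$$(z_j)_a=(M_jv_{j-1})_a+\|P_{j,a}v_{j-1}\|\,\xi_{j,a}, \tag{5.4}$$

where the $\xi_{j,a}$ are new independent $N(0,1/n)$ variables. We use the same $\xi$ for all $t$.

For large $n$, the resulting curves $v_j(t)$ are almost surely smooth and have more than $2h$ nonzero entries for every $t$. This is clear for $j=0$. If it holds for $j-1$, then $P_{j,a}v_{j-1}(t)\ne0$ for every light row $a$, so $z_j(t)$ is smooth. Two light coordinates $a,a'$ of $z_j$ vanish at the same $t$ only if $(\xi_{j,a},\xi_{j,a'})$ lies on a given smooth planar curve. This has probability zero. Hence $z_j(t)$ always has at least $n-h-1>2h$ nonzero entries.

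For a light row define

$$\kappa_{j,a}=\frac{(z_j-M_jv_{j-1})_a}{\|P_{j,a}v_{j-1}\|^2},$$

and put $\kappa_{j,a}=0$ for a heavy row. Differentiating (5.4) in $t$ gives

$$(\dot z_j)_a=(M_j\dot v_{j-1})_a+\kappa_{j,a}\langle P_{j,a}v_{j-1},\dot v_{j-1}\rangle. \tag{5.5}$$

Let $E_j$ have the entry $\kappa_{j,a}(v_{j-1})_c$ at each revealed position $(a,c)$, and zeros elsewhere. Since $\langle v_{j-1},\dot v_{j-1}\rangle=0$, equation (5.5) gives

$$\dot v_j=\|z_j\|^{-1}J_j\dot v_{j-1},\qquad J_j=(I-v_jv_j^T)(M_j-E_j). \tag{5.6}$$

Thus $\dot v_q$ is a function of $(t,\mathcal T,z_1,\dots,z_q)$. We use (5.6) to define it in the original experiment as well.

We have $|\frac{d}{dt}\varphi(u-v_q)|\le n^2\|u-v_q\|\,\|\dot v_q\|\,\varphi(u-v_q)$, and the output bit depends only on $(u,\mathcal T)$. Integrating in $t$, and using Tonelli's theorem and (5.3), we obtain

$$|\Phi(\pi/2)-\Phi(0)|\le n\int_0^{\pi/2}\mathbf E_t\big[\|g\|\,\|\dot v_q\|\big]\,dt. \tag{5.7}$$

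From now on $t$ is fixed and we work in experiment (5.2). Write $X\prec Y$ if, for all $\gamma,\gamma'>0$, we have $\mathbf P(X>n^\gamma Y)\le n^{-\gamma'}$ for large $n$, uniformly in $t$ and in the algorithm. Put $\delta=\sqrt{h/n}$.

*Step 2: bounds that do not involve the algorithm.* The $z_j$ are independent $N(0,I/n)$ vectors. We may realize the matrices as

$$W_j=z_jv_{j-1}^T+G_j(I-v_{j-1}v_{j-1}^T), \tag{5.8}$$

where the $G_j$ have independent $N(0,1/n)$ entries and are independent of all the $z_i$ and of $g$. In particular,

$$W_j^Tv_j=\|z_j\|v_{j-1}+(I-v_{j-1}v_{j-1}^T)G_j^Tv_j.$$

Gaussian tail bounds give

$$\|W_j\|+\|z_j\|^{-1}\prec1,\qquad \|z_j\|_\infty+\|v_j\|_\infty+\|W_j^Tv_j\|_\infty\prec n^{-1/2}. \tag{5.9}$$

Also $\|v_0\|_\infty\le\sqrt{2/n}$. Next, with the maxima taken over coordinate projectors $P,P'$ of rank at most $h$,

$$\max\|PW_jP'\|\prec\delta,\qquad \max\|PW_{j+1}W_jP'\|\prec\delta. \tag{5.10}$$

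The first bound follows from (P1) with $\lambda=\sqrt h\log n$ and a union bound over at most $n^{2h}$ pairs of rank $h$. For the second, condition on $W_j$. Then apply the same argument to $PW_{j+1}$ restricted to the range of $W_jP'$, which has dimension at most $h$.

*Step 3: the adaptively chosen entries.* Condition on $z_1,\dots,z_q$ and $g$, which fixes $u$. By (5.8), the rows of all the matrices are now independent. Row $a$ of $W_j$ is an $N(0,I/n)$ vector $w$ conditioned on $\langle w,v\rangle=(z_j)_a$, where $v=v_{j-1}$. By (5.9) we may assume $2h\|v\|_\infty^2\le1/2$.

Follow this row as long as it is light, including the query that makes it heavy, if there is one. Let $U$ be its current set of unrevealed positions. Then $\|v_U\|^2\ge1/2$ throughout. The number

$$\kappa=\langle w_U,v_U\rangle/\|v_U\|^2$$

is determined by $(z_j)_a$ and the revealed entries. When position $c\in U$ is revealed, $w_c$ is conditionally Gaussian with mean $\kappa v_c$ and variance at most $1/n$. The value of $\kappa$ changes by

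$$-\frac{v_c\,(w_c-\kappa v_c)}{\|v_{U\setminus\{c\}}\|^2}.$$

So $\kappa$ is a martingale that starts at $(z_j)_a$. Its increments are conditionally Gaussian, with total conditional variance at most $4/n$. Hence

$$\mathbf P\big(\sup|\kappa-(z_j)_a|\ge\lambda/\sqrt n\big)\le2e^{-\lambda^2/8}.$$

Thus $\sup|\kappa|\prec n^{-1/2}$, simultaneously for all rows. For a row that stays light, the final value of $\kappa$ is $\kappa_{j,a}$. The matrix $E_j$ has at most $2hn$ nonzero entries, so

$$\|E_j\|\le\|E_j\|_F\prec\sqrt{hn}/n=\delta. \tag{5.11}$$

Let $N_j$ contain the entries of $W_j$ revealed by counted queries, with zeros elsewhere. Split each such entry into its conditional mean and a centered part. There are at most $h^2$ means, and their largest modulus is $\prec1/n$. They form a matrix of Frobenius norm $\prec h/n\le\delta$.

The centered parts form a matrix martingale. Each row and column receives at most $h$ counted queries, so both predictable quadratic variations have norm at most $h/n=\delta^2$. Replace by zero any increment of modulus greater than $\delta$. By symmetry this preserves the martingale property, and it changes the sum with probability at most $2h^2e^{-h/2}$. Now (P3) gives

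$$\|N_j\|\prec\delta. \tag{5.12}$$

*Step 4: three consecutive factors contract.* Let $R_j$ and $C_j$ be the coordinate projectors onto the heavy rows and the heavy columns of $W_j$. Then

$$M_j=R_jW_j+W_jC_j-R_jW_jC_j+(I-R_j)N_j(I-C_j).$$

By (5.9), both $\|v_j^TR_jW_j\|$ and $\|v_j^TW_jC_j\|$ are $\prec\delta$. Together with (5.10)–(5.12), this gives

$$J_j=R_jW_j+W_jC_j+\Delta_j,\qquad \|\Delta_j\|\prec\delta.$$

Expand $J_{j+1}J_jJ_{j-1}$. Every term containing some $\Delta_i$ has norm $\prec\delta$. The other terms are of two kinds.

- If the middle factor is $R_jW_j$, the term contains $R_jW_jR_{j-1}$ or $R_jW_jW_{j-1}C_{j-1}$.
- If the middle factor is $W_jC_j$, the term contains $C_{j+1}W_jC_j$ or $R_{j+1}W_{j+1}W_jC_j$.

Each of these four products has norm $\prec\delta$ by (5.10). Therefore $\|J_{j+1}J_jJ_{j-1}\|\prec\delta$, and (5.6) yields

$$\|\dot v_q\|\prec\delta^{q/3}\le n^{-2}.$$

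It remains to control the exceptional events. The number $|\kappa_{j,a}|\,\|P_{j,a}v_{j-1}\|$ is at most the norm of row $a$ of $W_j$. So (5.5) always gives

$$\|\dot v_q\|\le\prod_{j=1}^q\frac{2\|W_j\|_F}{\|z_j\|}.$$

By Hölder's inequality, the second moment of $\|g\|\|\dot v_q\|$ is at most $n^{O(q)}$. By the Cauchy–Schwarz inequality, the exceptional events then contribute less than any fixed inverse power of $n$. Since $\|g\|\prec n^{1/2}$, we conclude that $\mathbf E_t[\|g\|\|\dot v_q\|]\le n^{-3/2+o(1)}$. The lemma follows from (5.7). ∎

**Theorem 5.4.** *For every $\eta\in(0,1)$ there are $c_\eta,\varepsilon_\eta,d_\eta,K_\eta>0$ with the following property. Let $d\ge d_\eta$ and $K\ge K_\eta$. Suppose that an algorithm, given an admissible instance and an index $i$, estimates $|(p(A)b)_i|$ within $\varepsilon_\eta$ with probability at least $2/3$. Then it makes at least $c_\eta K^{2-2\eta}$ calls in the worst case.*

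*Proof.* Put $r=d_\eta=q+1$, and let $n$ be the largest even integer not exceeding $K/r^3$. In experiment (5.2), set

$$S_j=\operatorname{sign}(W_j)/\sqrt n\quad(j\le q),\qquad S_r=u^T,$$

where the sign is taken entrywise. The hypotheses of Lemma 5.1 hold with probability $1-o(1)$. The output block consists of a single index $i$. Given $u$, each oracle call can be simulated with at most one query to the $W_j$.

For fixed vectors $x,x'$, the inner product $\langle W_jx,S_jx'\rangle$ is a sum over $n$ independent rows. Its mean is $\sqrt{2/\pi}\,\langle x,x'\rangle$ and its variance is $O(\|x\|^2\|x'\|^2/n)$. In the same way, $\|W_jx\|^2$ and $\|S_jx\|^2$ concentrate around $\|x\|^2$. By induction on $j$, and since $\|g\|/n\to0$ in probability,

$$u^TS_q\cdots S_1b\longrightarrow a\cos t\quad\text{in probability},\qquad a=(2/\pi)^{q/2}.$$

Choose $\theta$ with $2r\theta^2C^r\le a/8$. By Lemma 5.1, with probability $1-o(1)$, the number $(C/\theta)^r|(p(A)b)_i|$ is at least $3a/4$ when $t=0$ and at most $a/4$ when $t=\pi/2$.

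Take $\varepsilon_\eta=a(\theta/C)^r/5$. Thresholding the estimate gives a test with $\Phi(0)-\Phi(\pi/2)\ge1/3-o(1)$. By Lemma 5.3, the algorithm needs more than $h^2=\Omega_\eta(K^{2-2\eta})$ calls. ∎

On the same instances QSVT needs $\tilde O_\eta(K^{1/2})$ coherent calls. Hence the classical exponent of $d\|A\|_F$ is exactly four, even for a problem with a one-bit answer. For sampling, our bounds match up to logarithmic factors. For estimating one entry they match only in the exponent, and we have not shown that the loss $K^{2\eta}$ can be made polylogarithmic.

## Appendix (Chebyshev polynomials)

We have $T_j(\cos\vartheta)=\cos j\vartheta$ and $U_j(\cos\vartheta)=\sin((j+1)\vartheta)/\sin\vartheta$. Hence, on $[-1,1]$,

$$|T_j(x)|\le1,\qquad |U_j(x)|\le\min\{j+1,(1-x^2)^{-1/2}\}. \tag{A.1}$$

We also use two classical inequalities [5]. For a polynomial $f$ of degree at most $D$, with maxima taken over $[-1,1]$:

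- *Markov:* $\max|f'|\le D^2\max|f|$.
- *Schur:* $\max|f|\le(D+1)\max\sqrt{1-x^2}\,|f(x)|$.

Bounds on Clenshaw iterates related to part (i) below, for $\rho=1$, appear in [2].

**Lemma A.1.** *Let $f=c_0/2+\sum_{j=1}^Dc_jT_j$ be bounded. For $\rho\in[0,1]$, $x\in[-1,1]$ and $0\le k\le D$:*

*(i)* $\ \big|\sum_{j=k}^Dc_j\rho^{j-k}U_{j-k}(x)\big|\le\Lambda_D\min\{D+1,(1-x^2)^{-1/2}\}$;

*(ii)* $\ \big|c_0/2+\sum_{j=1}^Dc_j\rho^jT_j(x)\big|\le1$.

*Proof.* We have $c_j=\frac1\pi\int_{-\pi}^\pi f(\cos s)e^{-\mathrm ijs}ds$. In particular $|c_j|\le2$. Summing a geometric series gives, for $k\le l\le D$,

$$\Big|\sum_{j=k}^lc_je^{\mathrm ij\vartheta}\Big|\le\frac1\pi\int_{-\pi}^\pi\min\{D+1,\pi/|s|\}\,ds=\Lambda_D.$$

The sum $\sum_{j=k}^Dc_j\rho^{j-k}e^{\mathrm ij\vartheta}$ is a convex combination of these partial sums, so it obeys the same bound. Multiply it by $e^{-\mathrm i(k-1)\vartheta}$, take the imaginary part, and divide by $\sin\vartheta$. This gives the bound $\Lambda_D(1-x^2)^{-1/2}$ in (i). Schur's inequality, applied for fixed $\rho$, gives the bound $(D+1)\Lambda_D$.

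For $\rho<1$, the sum in (ii) is the average of $f(\cos s)$ against the Poisson kernel. For $\rho=1$ it is $f(x)$. ∎

**Lemma A.2.** *For $0<\delta\le1/6$ there is an odd bounded polynomial $\psi$ of degree $O(\log(1/\delta))$ that is nondecreasing on $[-1,1]$ and satisfies $|\psi(x)-2x|\le\delta$ for $|x|\le1/4$.*

*Proof.* Let $N=\lceil250\log(1/\delta)\rceil$. Let $\chi(s)$ be the probability that a binomial variable with parameters $N$ and $s^2$ is at most $N/9$. This is an even polynomial of degree at most $2N$, with values in $[0,1]$ on $[-1,1]$. By Hoeffding's inequality, $\chi\ge1-\delta$ on $[0,1/4]$ and $\chi\le\delta$ on $[2/5,1]$.

Set $\psi(x)=2\int_0^x\chi(s)\,ds$. Then $\psi$ is odd and nondecreasing on $[-1,1]$, and $\psi(1)\le4/5+6\delta/5\le1$. For $|x|\le1/4$ we have $|\psi(x)-2x|\le2\delta|x|\le\delta$. ∎

## References

[1] S. Aaronson and A. Ambainis, *Forrelation: a problem that optimally separates quantum from classical computing*, SIAM J. Comput., 47, 2018.

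[2] A. Bakshi and E. Tang, *An improved classical singular value transformation for quantum machine learning*, SODA, 2024.

[3] M.-F. Balcan, Y. Li, D. P. Woodruff and H. Zhang, *Testing matrix properties, optimally*, SODA, 2019.

[4] N. Bansal and M. Sinha, *k-Forrelation optimally separates quantum and classical query complexity*, STOC, 2021.

[5] P. Borwein and T. Erdélyi, *Polynomials and Polynomial Inequalities*, Springer, 1995.

[6] N.-H. Chia, A. Gilyén, T. Li, H.-H. Lin, E. Tang and C. Wang, *Sampling-based sublinear low-rank matrix arithmetic framework for dequantizing quantum machine learning*, STOC, 2020.

[7] C. W. Clenshaw, *A note on the summation of Chebyshev series*, Math. Tables Aids Comput., 9, 1955.

[8] A. Gilyén, Z. Song and E. Tang, *An improved quantum-inspired algorithm for linear regression*, Quantum, 6, 2022.

[9] A. Gilyén, Y. Su, G. H. Low and N. Wiebe, *Quantum singular value transformation and beyond: exponential improvements for quantum matrix arithmetics*, STOC, 2019.

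[10] A. Grønlund and K. G. Larsen, *An exponential separation between quantum and quantum-inspired classical algorithms for linear systems*, preprint, 2024.

[11] Y. Li and D. P. Woodruff, *Tight bounds for sketching the operator norm, Schatten norms, and subspace embeddings*, APPROX/RANDOM, 2016.

[12] N. S. Mande and C. Shao, *Lower bounds for quantum-inspired classical algorithms via communication complexity*, Quantum, 9, 2025.

[13] A. Montanaro and C. Shao, *Quantum and classical query complexities of functions of matrices*, STOC, 2024.

[14] I. Necoara, *Faster randomized block Kaczmarz algorithms*, SIAM J. Matrix Anal. Appl., 40, 2019.

[15] G. Pisier, *Remarques sur un résultat non publié de B. Maurey*, Séminaire d'Analyse Fonctionnelle, École Polytechnique, 1980–1981.

[16] C. Shao and A. Montanaro, *Faster quantum-inspired algorithms for solving linear systems*, ACM Trans. Quantum Comput., 3, 2022.

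[17] A. A. Sherstov, A. A. Storozhenko and P. Wu, *An optimal separation of randomized and quantum query complexity*, STOC, 2021.

[18] E. Tang, *A quantum-inspired classical algorithm for recommendation systems*, STOC, 2019.

[19] J. A. Tropp, *Freedman's inequality for matrix martingales*, Electron. Commun. Probab., 16, 2011.

[20] R. Vershynin, *Introduction to the non-asymptotic analysis of random matrices*, in Compressed Sensing: Theory and Applications, Cambridge University Press, 2012.
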